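\documentclass[twoside,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\A}{\mathcal{A}}
\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\FV}{FV}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Hilbert metrics and isoperimetric inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the filling functions of every Hilbert geometry in every
degree, up to constants depending only on the dimension. They are Euclidean
below the largest dimension of a simplex that is a section of a projective
limit of the domain, and at most linear from that dimension on. In
particular, the bottom of the spectrum vanishes if and only if the domain
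degenerates projectively to a simplex. We also identify the normed spaces
that embed isometrically in a Hilbert geometry. The Euclidean plane is not
among them.
\end{abstract}

\section{Introduction}

In Section 6.B$_2$ of \cite{Gr}, Gromov predicted that the filling problem
in nonpositive curvature changes character at the rank. Cycles of lower
dimension should be as hard to fill as in Euclidean space, while all others
should obey a linear inequality, as in hyperbolic space. This note proves
the counterpart of that prediction for Hilbert geometries. In top degree, it
settles the problem of deciding which Hilbert geometries have a spectral
gap.

Let $D\subset\R^n$, $n\ge2$, be a bounded convex domain. If a chord with
endpoints $\bar x,\bar y$ carries the points $\bar x,x,y,\bar y$ in this
order, then Hilbert's distance is
\[
h(x,y)=\log\frac{|\bar x-y|\,|\bar y-x|}{|\bar x-x|\,|\bar y-y|}.
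\]
It is projectively invariant. A \emph{section} of $D$ is a nonempty
intersection of $D$ with an affine subspace, and $h$ restricts to the
Hilbert metric of every section. Throughout, $c$ and $C$ denote positive
constants that depend only on $n$ and may change from line to line.

The flat case is understood. The first assertion below is in \cite{Nu} and
\cite{dlH}, and the second is due to Foertsch and Karlsson \cite{FK}.

\begin{theorem}\label{simplex}
Give $\R^{n+1}/\R(1,\dots,1)$ the norm $\max_i\tau_i-\min_i\tau_i$. Then
$\tau\mapsto(e^{\tau_i}/\sum_l e^{\tau_l})_i$ is an isometry onto the
Hilbert geometry of the open standard $n$-simplex. Only simplices have a
Hilbert geometry isometric to a normed space.
\end{theorem}

Let $K\subset D$ be convex, the main case being $K=D$. A \emph{chain} in $K$
is an integral current with compact support in $K$, for instance a Lipschitz
chain. Its mass $\M$ is its Hausdorff measure for $h$, counted with
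multiplicity. For a $k$-cycle $Z$ in $K$, let $\Fill(Z)$ be the infimal mass
of a chain in $K$ with boundary $Z$, and put
\[
\FV_k(m)=\sup\{\Fill(Z): Z \text{ a $k$-cycle in } K,\ \M(Z)\le m\}.
\]

A \emph{projective limit} of $D$ is a bounded convex domain that is a
Hausdorff limit of projective images of $D$. The \emph{rank} of $D$ is the
largest dimension of an open simplex that is a section of a projective limit
of $D$. Finally, let $\delta_j(K)\in[0,\infty]$ be the supremum of
$\dist(x,\partial\Delta)$, where $\Delta$ is the convex hull of $j+1$ points
of $K$, $x\in\Delta$, and $\partial\Delta$ is the union of the convex hulls
of $j$ of these points.

In Section \ref{sec-proof} we prove:

\begin{theorem}\label{main}
Let $D$ have rank $r$, and let $1\le k\le n-1$.
\begin{description}
\item[(i)] If $k<r$, then
$c\,m^{(k+1)/k}\le\FV_k(m)\le C\,m^{(k+1)/k}$ for all $m>0$.
\item[(ii)] If $k\ge r$, then there is $A<\infty$ such that
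$\Fill(Z)\le A\,\M(Z)$ for every $k$-cycle $Z$ in $D$.
\end{description}
More precisely, for every convex $K\subset D$ and all $m>0$,
\begin{equation}\label{profile}
c\,m\min\{\delta_{k+1}(K),\,m^{1/k}\}\ \le\ \FV_k(m)\ \le\
C\,m\min\{1+\delta_{k+1}(K),\,m^{1/k}\}.
\end{equation}
\end{theorem}

For $K=D$ one has $\delta_{k+1}(D)\ge c$, so the two sides of
\eqref{profile} agree up to a factor depending only on $n$. No regularity of
$\partial D$ and no group action is assumed. When there is a group, limits
are unnecessary. The next statement covers all divisible convex sets and all
convex cocompact projective actions.

\begin{corollary}\label{groups}
Let a group of projective automorphisms of $D$ act cocompactly on a closed
convex subset $K$ of $D$. Let $r$ be the largest dimension of a section of
$D$ that is an open simplex contained in $K$. Then (i) and (ii) hold in $K$.
\end{corollary}

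Let $I(D)$ be the Cheeger constant, the infimum of
$\operatorname{area}(\partial U)/\operatorname{vol}(U)$ over smooth domains
$U\Subset D$. Let $\lambda_1(D)$ be the bottom of the spectrum, the infimum
of $\int|d\varphi|^2/\int\varphi^2$ over compactly supported Lipschitz
functions $\varphi\ne0$. Both are taken with respect to $h$.

\begin{corollary}\label{spectrum}
With $\delta=\delta_n(D)$, we have
\[
c\,\delta^{-1}\le I(D)\le C\,\delta^{-1},\qquad
c\,\delta^{-2}\le\lambda_1(D)\le C\,\delta^{-2}.
\]
In particular, $\lambda_1(D)=0$ if and only if the $n$-simplex is a
projective limit of $D$.
\end{corollary}

Colbois and Vernicos proved that a plane Hilbert geometry has $\lambda_1>0$
exactly when it is Gromov hyperbolic \cite{CV1}. They also showed that in
higher dimensions hyperbolicity is sufficient but not necessary \cite{CV2}.
Vernicos \cite{Ve} identified the vanishing of $\lambda_1$ with amenability
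and observed that a polytopal limit forces it. To our knowledge the converse
was open for $n\ge3$. The case $r=1$ of Theorem \ref{main} follows from
Benoist's criterion for hyperbolicity \cite{Be}, and symmetric domains are
covered by Leuzinger \cite{Le}. For general $D$, the best bounds we know come
from Wenger's theorems: a Euclidean inequality in all degrees \cite{W1}, and
$o(m^{(k+1)/k})$ from the asymptotic rank on \cite{W2}.

For Hadamard spaces of rank two and finite asymptotic Nagata dimension,
Lang, Stadler and Urech \cite{LSU} reach every exponent larger than one. We
also recall, without having been able to check it, a 2026 preprint of
Peteranderl that reaches the linear exponent for Hadamard spaces of finite
asymptotic Nagata dimension by a self-improvement argument. The last step of
our proof is of that kind. A Hilbert geometry is a Hadamard space only if $D$
is an ellipsoid \cite{KS}, and we make no claim about Gromov's conjecture for
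Hadamard spaces.

Section \ref{sec-asympt} contains the proof of Corollary \ref{spectrum} and
of the following result.

\begin{theorem}\label{normed}
Let $(E,\|\cdot\|)$ be a finite dimensional normed space and let $L\ge1$.
The following are equivalent.
\begin{description}
\item[(i)] There are an $n$-dimensional Hilbert geometry $(D,h)$, a number
$A\ge0$ and a map $f:E\to D$ such that, for all $x,y\in E$,
\[
\|x-y\|-A\le h(f(x),f(y))\le L\|x-y\|+A .
\]
\item[(ii)] There are linear forms $T_0,\dots,T_n$ on $E$ such that, for all
$v\in E$,
\[
\|v\|\le\max_iT_i(v)-\min_iT_i(v)\le L\|v\| .
\]
\end{description}
In particular, a normed space that embeds isometrically in $(D,h)$ is
polyhedral, and every Hilbert geometry has Euclidean rank one.
\end{theorem}

Bletz-Siebert and Foertsch \cite{BF} proved the last assertion in dimension
three and for $C^1$ boundaries, leaving the general case open.

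Our argument has a parallel in \cite{FK}. A chord between boundary
points either lies in the boundary or crosses the domain, and in the second
case a Gromov product stays bounded \cite{KN}. Foertsch and Karlsson rescale
and use compactness to show that a flat geometry has little room for chords
of the second kind. We use a similar alternative for faces of every dimension. If
all faces of a sequence of simplices recede from a base point, they end up in
the boundary of a limit, and a flat simplex appears (Proposition \ref{rank}).
If some face always stays close, then the simplex, read in the coordinates of
Theorem \ref{simplex}, loses one dimension of volume (Lemma \ref{volume}).
The proof of Theorem \ref{normed}, like theirs, involves rescaling and counting.

Slim projective simplices are studied by Islam and Rago \cite{IR}. We claim
no novelty for that notion, nor for Proposition \ref{rank} when $j=2$ or in
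the cocompact case. Tamburelli \cite{Ta} has bounded the volume of
top-dimensional simplices in irreducible divisible domains. Nagata covers are
a known tool for filling problems \cite{BWY,LSU}, and averaging over
deformations goes back to Federer and Fleming.

\section{The proof of Theorem \ref{main}}\label{sec-proof}

Let $\A$ be the set of affine functions that are positive on $D$. It contains
the constant $1$. We use the standard formulas
\begin{equation}\label{birkhoff}
h(x,y)=\sup_{\phi,\psi\in\A}\log\frac{\phi(x)\psi(y)}{\phi(y)\psi(x)},
\qquad
\|v\|_x:=\sup_{\phi\in\A}\frac{|d\phi(v)|}{\phi(x)} .
\end{equation}
The unit ball of $\|\cdot\|_x$ consists of the $v$ with $x\pm v\in\overline
D$. The Finsler norm of $h$ lies between $\|v\|_x$ and $2\|v\|_x$. Straight
segments are geodesics, and metric balls are convex. From \eqref{birkhoff} one
reads off
\begin{gather}
\phi(x)\le e^{h(x,y)}\phi(y)\quad(\phi\in\A),\qquad
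\|v\|_y\le e^{h(x,y)}\|v\|_x,\label{harnack}\\
\log(1+\|v\|_x)\le h(x,x+v)\le\log\frac{1+\|v\|_x}{1-\|v\|_x},\label{local}\\
\|\theta v\|_{\theta p+(1-\theta)q}\le\|v\|_p
\qquad(p,q\in D,\ 0\le\theta\le1).\label{convex}
\end{gather}
The upper bound in \eqref{local} requires $\|v\|_x<1$.

On $j$-vectors, let $\|\cdot\|_x$ be the largest norm with
$\|\xi_1\wedge\dots\wedge\xi_j\|_x\le\prod\|\xi_i\|_x$. By John's ellipsoid
theorem, every simple $j$-vector $\xi$ has a factorization with
$\prod\|\xi_i\|_x\le C\|\xi\|_x$. For the same reason, $\M$ agrees up to a
factor $C$ with the integral of $\|\cdot\|_x$ over the chain, and with the
mass of \cite{AK}. We use the area and homotopy formulas for Lipschitz maps
\cite{Fe}, and the following two results.

\begin{theorem}[{\cite[Section 3]{LS}}]\label{nagata}
Let $Y$ be a homogeneous Hadamard manifold. There are $N$ and $\gamma$ such
that, for every $s>0$, $Y$ has a cover by sets of diameter at most $\gamma s$
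with the property that each set of diameter at most $s$ meets at most $N$ of
them.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.2]{W1}}]\label{wenger}
Let $X$ be a complete metric space. Suppose that, for $1\le l\le k$, every
integral $l$-cycle $Z$ with bounded support has a filling of mass at most
$\gamma\operatorname{diam}(\operatorname{spt}Z)\,\M(Z)$. Then every integral
$k$-cycle $Z$ has a filling of mass at most $\gamma'\,\M(Z)^{(k+1)/k}$, where
$\gamma'$ depends only on $\gamma$ and $k$.
\end{theorem}

The first two lemmas adapt these results to our setting. The passage from
points to ellipsoids in the first one is a standard device.

\begin{lemma}\label{cover}
There are $N$ and $C_0$, depending only on $n$, such that for every $s\ge1$
the domain $D$ has a cover by sets of diameter at most $C_0s$, with each set
of diameter at most $s$ meeting at most $N$ of them.
\end{lemma}

\begin{proof}
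For two norms $P,Q$ on the same space, put
$d(P,Q)=\log\sup(P/Q)+\log\sup(Q/P)$. This is a pseudometric. Identify
$\R^{n+1}$ with the dual of the space of affine functions on $\R^n$, and give
it the norms
\[
P_x(\xi)=\sup_{\phi\in\A}\frac{|\xi(\phi)|}{\phi(x)},\qquad x\in D.
\]
Then $\sup(P_y/P_x)=\sup_{\phi}\phi(x)/\phi(y)$, the left side being attained
at evaluation at $x$. Hence $d(P_x,P_y)=h(x,y)$.

By John's theorem there is a Euclidean norm $Q_x$ with
$d(P_x,Q_x)\le\frac12\log(n+1)$. Therefore
\[
|d(Q_x,Q_y)-h(x,y)|\le\log(n+1).
\]
Euclidean norms up to scale form the symmetric space
$SL_{n+1}(\R)/SO_{n+1}$, on which $d$ is bi-Lipschitz to the Riemannian
distance. Pull back by $x\mapsto Q_x$ a cover from Theorem \ref{nagata} at
scale $Cs$. Since $s\ge1$, the additive error is absorbed in the constants.
\end{proof}

\begin{lemma}\label{homotopy}
Let $Z$ be a $k$-cycle in $K$, and let $f:K\to K$ be $L$-Lipschitz with
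$h(x,f(x))\le R$ on the support of $Z$. Then
\[
\Fill(Z-f_\#Z)\le C(1+L)^kR\,\M(Z).
\]
Moreover $\Fill(Z)\le C\,\M(Z)^{(k+1)/k}$.
\end{lemma}

\begin{proof}
Let $H(t,x)=(1-t)x+tf(x)$. By \eqref{convex}, the derivative of $H(t,\cdot)$
in a direction $v$ tangent to $Z$ has norm at most
\[
\|v\|_x+\|df(v)\|_{f(x)}\le(1+2L)\|v\|_x
\]
at the point $H(t,x)$. Each path $H(\cdot,x)$ has length at most $R$. So the
chain $H_\#([0,1]\times Z)$, whose boundary is $f_\#Z-Z$, has mass at most
$C(1+L)^kR\,\M(Z)$.

Taking $f$ constant gives the hypothesis of Theorem \ref{wenger}, with
$\gamma=C$, in every compact convex subset of $D$. Apply that theorem in the
convex hull of the support of $Z$.
\end{proof}

We turn to the alternative described in the introduction. Suppose that
$x\in\Delta$ and $\dist(x,\partial\Delta)>\rho>0$. By Carath\'eodory's
theorem $\Delta$ is then a nondegenerate simplex. If $W$ is its affine span,
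the closed ball $B_W(x,\rho)$ of the section $W\cap D$ lies in the interior
of $\Delta$, because it is connected and misses $\partial\Delta$.

\begin{proposition}\label{rank}
Let $1\le j\le n$. Then $\delta_j(K)=\infty$ if and only if there are
projective maps $g_i$ such that $g_iD$ converges to a bounded convex domain
$D'$, the closures of $g_iK$ converge to a set $K'$, and some $j$-dimensional
section of $D'$ is an open simplex contained in $K'$. In the setting of
Corollary \ref{groups} one can take $D'=D$ and $K'=\overline K$.
\end{proposition}

\begin{proof}
Suppose $\delta_j(K)=\infty$. Choose $j$-simplices $\Delta_i\subset K$ with
affine spans $W_i$, and points $x_i$ with $B_{W_i}(x_i,i)\subset\Delta_i$.
Benz\'ecri's theorem \cite{Bz} says that the projective group acts
cocompactly on pointed properly convex domains. So, along a subsequence,
there are $g_i$ with $g_iD\to D'$ and $g_ix_i\to x'\in D'$. In the setting of
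Corollary \ref{groups} we take the $g_i$ in the given group.

We may assume that $\overline{g_iK}\to K'$, that $g_iW_i$ converges to a
$j$-plane $W$, and that the vertices of $g_i\Delta_i$ converge. Let
$\Delta'\subset K'$ be the convex hull of the limit vertices. The Hilbert
metrics converge locally uniformly on $D'$. Hence every point of $W\cap D'$
is a limit of points of $g_iW_i$ at bounded distance from $g_ix_i$, and so
belongs to $\Delta'$. Thus
\[
W\cap D'\subset\Delta'\subset W\cap\overline{D'}=\overline{W\cap D'},
\]
and $W\cap D'$ is the interior of the $j$-simplex $\Delta'$.

Conversely, let $S\subset K'$ be such a section. For every $\rho$, some
compact $j$-simplex in $S$ contains a ball of $S$ of radius $\rho+1$.
Approximating its vertices by points of $g_iK$ gives $\delta_j(K)\ge\rho$.
\end{proof}

\begin{lemma}\label{ball}
Let $0<\rho<\delta_j(K)$. Then the Euclidean $j$-ball of radius $\rho$ has a
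smooth $C$-bi-Lipschitz embedding in $(K,h)$. Moreover $\delta_j(D)\ge c$ for
$1\le j\le n$.
\end{lemma}

\begin{proof}
Choose $\Delta$, $W$ and $x$ with $B_W(x,\rho)$ in the interior of $\Delta$.
By John's theorem and a dilation, it suffices to embed a ball of radius at
least $\rho/4$ of some $j$-dimensional normed space. All vectors below are
parallel to $W$.

If $\rho<1$, take the set of points $x+v$ with $\|v\|_x\le\rho/4$. It lies in
$B_W(x,\rho)$ by \eqref{local}. By \eqref{harnack}, $h$ is bi-Lipschitz to
$\|\cdot\|_x$ on it, with a universal constant.

If $\rho\ge1$, let $y\in B:=B_W(x,\rho/2)$. By \eqref{local}, we have $y\pm
v\in\Delta$ whenever $\|v\|_y\le1/5$. So at $y$ the Finsler norm of the
interior of $\Delta$ is at most $10$ times that of $D$. As $B$ is convex, the
Hilbert metric $h_\Delta$ of the interior of $\Delta$ satisfies $h\le
h_\Delta\le10h$ on $B$. The $h_\Delta$-ball of radius $\rho/2$ about $x$ lies
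in $B$, and it is a normed ball by Theorem \ref{simplex}.

For the last claim, fix $x\in D$. By John's theorem there is a $j$-simplex
that contains $x$ and whose boundary points $x+v$ satisfy $c\le\|v\|_x\le1/2$.
Now use the lower bound in \eqref{local}.
\end{proof}

The other side of the alternative is a volume estimate. The parameters $u$
below are the flat coordinates of Theorem \ref{simplex}.

\begin{lemma}\label{volume}
Suppose that $\delta=\delta_j(K)<\infty$. Let $q_0,\dots,q_j\in K$ and
$c_0,\dots,c_j>0$. For $u\in\R^j$ put $w_0=c_0$, $w_i=c_ie^{u_i}$ for $i\ge1$,
and
\[
\theta_i=\frac{w_i}{\sum_l w_l},\qquad y=\sum_i\theta_iq_i,\qquad
v_i=\theta_i(q_i-y).
\]
Then $\|v_i\|_y\le1$, and for every $s>0$
\[
\int_{[0,s]^j}\|v_1\wedge\dots\wedge v_j\|_y\,du\le4j(1+\delta)\,s^{j-1}.
\]
\end{lemma}

\begin{proof}
Define
\[
\beta_i=\sup_{\phi\in\A}\frac{w_i\phi(q_i)}{\sum_{l\ne i}w_l\phi(q_l)},
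\qquad\text{so that}\qquad
\frac{\beta_i}{1+\beta_i}=\sup_{\phi\in\A}\frac{\theta_i\phi(q_i)}{\phi(y)}.
\]
We have $d\phi(v_i)/\phi(y)=\theta_i\phi(q_i)/\phi(y)-\theta_i$. Both terms on
the right lie in $[0,\beta_i/(1+\beta_i)]$, the second because $1\in\A$. Hence
$\|v_i\|_y\le\min\{1,\beta_i\}$. Since $\sum_iv_i=0$, the factor $v_1$ in
$v_1\wedge\dots\wedge v_j$ can be replaced by $-v_0$. Therefore
\begin{equation}\label{wedge}
\|v_1\wedge\dots\wedge v_j\|_y\le\min\{1,\beta_0,\dots,\beta_j\}.
\end{equation}

We claim that $\min_i\beta_i\le2e^{2\delta}$. By the definition of $\delta$,
there are an index $i$ and a convex combination $z=\sum_{l\ne i}\zeta_lq_l$
with $h(y,z)\le\delta$. If $\zeta_l\le2e^\delta\theta_l$ for all $l\ne i$,
then \eqref{harnack} gives, for all $\phi\in\A$,
\[
\theta_i\phi(q_i)\le\phi(y)\le e^\delta\phi(z)
\le2e^{2\delta}\sum_{l\ne i}\theta_l\phi(q_l),
\]
so $\beta_i\le2e^{2\delta}$. Otherwise $\zeta_l>2e^\delta\theta_l$ for some
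$l$. Then
\[
2e^\delta\theta_l\phi(q_l)\le\phi(z)\le e^\delta\phi(y)
\]
for all $\phi\in\A$, so $\beta_l\le1$. The claim follows.

Let $g(\beta)=\min\{1,\beta\}$ for $\beta\le2e^{2\delta}$, and $g(\beta)=0$
otherwise. By \eqref{wedge} and the claim, the integrand is at most
$\sum_ig(\beta_i)$. Also
\[
\int_\R g(e^t)\,dt=1+\log2+2\delta\le2(1+\delta).
\]
For $i\ge1$, adding $t$ to $u_i$ multiplies $\beta_i$ by $e^t$. So
$g(\beta_i)$ has integral at most $2(1+\delta)s^{j-1}$ over the cube. Adding
$t$ to all coordinates multiplies $\beta_0$ by $e^{-t}$, and the cube is
covered by the lines of direction $(1,\dots,1)$ through its $j$ faces
$\{u_i=0\}$. So $g(\beta_0)$ has integral at most $2j(1+\delta)s^{j-1}$. Adding
up gives the lemma.
\end{proof}

We use this loss of volume to compress chains.

\begin{proposition}\label{compress}
Suppose that $\delta=\delta_j(K)<\infty$, where $1\le j\le n$. For every
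$s\ge1$ and every $j$-chain $V$ in $K$, there is a $C$-Lipschitz map $f:K\to
K$ such that $h(x,f(x))\le Cs$ for all $x\in K$ and
\[
\M(f_\#V)\le C\,\frac{1+\delta}{s}\,\M(V).
\]
\end{proposition}

\begin{proof}
Intersect the cover from Lemma \ref{cover} with $K$ and discard the empty
sets. Call the resulting sets $U_a$, and pick $p_a\in U_a$. Put
$\Lambda=4(2C_0+5)$ and
\[
\chi_a(x)=\Lambda\max\{0,\ s/4-\dist(x,U_a)\}.
\]
The set $J(x)=\{a:\dist(x,U_a)<s/2\}$ has at most $N$ elements. If $a\notin
J(x)$, then $\chi_a$ vanishes on the ball of radius $s/4$ about $x$. In
particular, only finitely many indices matter on the support of $V$.

Let the $u_a$ be independent and uniformly distributed in $[0,s]$. Define
\[
w_a(x)=e^{u_a}\bigl(e^{\chi_a(x)}-1\bigr),\qquad w=\sum_aw_a,\qquad
f(x)=\sum_a\frac{w_a(x)}{w(x)}\,p_a\in K .
\]
Every $x\in K$ lies in some $U_a$, so
\[
w(x)\ge e^{(2C_0+5)s}-1\ge e^{(2C_0+4)s}.
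\]
The points $p_a$ with $a\in J(x)$ lie in the ball of radius $(C_0+1)s$ about
$x$. By convexity, so does $y:=f(x)$. This bounds the displacement. By
\eqref{local}, it also gives $\|p_a-y\|_y\le e^{(2C_0+2)s}$ for $a\in J(x)$.

Along any rectifiable subset of $K$, the functions $\chi_a$ have tangential
differentials almost everywhere, with $|d\chi_a(v)|\le2\Lambda\|v\|_x$. Since
$dw_a=(w_a+e^{u_a})\,d\chi_a$, we have at such points
\[
df=\sum_{a\in J(x)}(v_a+\varepsilon_a)\,d\chi_a,\qquad
v_a=\frac{w_a}{w}(p_a-y),\quad
\varepsilon_a=\frac{e^{u_a}}{w}(p_a-y).
\]
As in Lemma \ref{volume}, $\|v_a\|_y\le1$. The bounds above give
$\|\varepsilon_a\|_y\le e^{-s}\le1/s$. Applying this along segments shows that
$f$ is $C$-Lipschitz for every choice of the $u_a$.

Let $\xi$ be the tangent $j$-vector of $V$ at $x$. Factor it with
$\prod\|\xi_i\|_x\le C\|\xi\|_x$ and expand. This gives
\begin{equation}\label{jacobian}
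\|(\textstyle\bigwedge^jdf)(\xi)\|_y\le C\|\xi\|_x
\displaystyle\Bigl(\frac1s+\sum_{S\subset J(x),\ |S|=j}\|v_S\|_y\Bigr),
\qquad v_S=\bigwedge_{a\in S}v_a .
\end{equation}
Fix $x$ and $S$. If $\chi_a(x)=0$ for some $a\in S$, then $v_S=0$. If
$\chi_b(x)=0$ for all $b\notin S$, then $\sum_{a\in S}v_a=0$, and again
$v_S=0$. In the remaining case, fix the $u_b$ with $b\notin S$ and put
\[
c_0=\sum_{b\notin S}w_b(x),\qquad
q_0=\frac1{c_0}\sum_{b\notin S}w_b(x)\,p_b\in K .
\]
Apply Lemma \ref{volume} to $q_0$ and the points $p_a$, $a\in S$, with
coefficients $c_0$ and $e^{\chi_a(x)}-1$. It shows that the mean of
$\|v_S\|_y$ over the $u_a$, $a\in S$, is at most $4j(1+\delta)/s$.

There are at most $2^N$ sets $S$. By \eqref{jacobian}, the area formula and
Fubini's theorem, the expectation of $\M(f_\#V)$ is at most
$C(1+\delta)s^{-1}\M(V)$. Some choice of the $u_a$ does at least as well.
\end{proof}

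\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{groups}]
Write $\delta=\delta_{k+1}(K)$. We first prove \eqref{profile}.

The upper bound $Cm^{(k+1)/k}$ is in Lemma \ref{homotopy}. Suppose that
$\delta<\infty$, and let $Z=\partial V$ be a $k$-cycle in $K$. Apply
Proposition \ref{compress} with $j=k+1$ and with $s$ a sufficiently large
dimensional multiple of $1+\delta$. Then $\M(f_\#V)\le\frac12\M(V)$. Since
$f_\#V$ fills $f_\#Z$, Lemma \ref{homotopy} gives
\[
\Fill(Z)\le\tfrac12\M(V)+C(1+\delta)\,\M(Z).
\]
Take the infimum over $V$. As $\Fill(Z)$ is finite, we obtain
\begin{equation}\label{linear}
\Fill(Z)\le C(1+\delta)\,\M(Z).
\end{equation}

For the lower bound, let $0<\rho<\delta$, and let $\iota$ be the embedding of
the Euclidean $(k+1)$-ball $B_\rho$ from Lemma \ref{ball}. Extending each
coordinate of $\iota^{-1}$ gives a $C$-Lipschitz map $\pi:D\to\R^{k+1}$. For
$\sigma\le\rho$ and an integer $\nu\ge1$, the cycle $Z=\nu\,\iota_\#\partial
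B_\sigma$ has mass at most $C_1\nu\sigma^k$, where $C_1$ depends only on $n$.
If $\partial V=Z$, then $\pi_\#V=\nu B_\sigma$ by the constancy theorem. Hence
$\M(V)\ge c\,\nu\sigma^{k+1}$. Given $m$, choose
\[
\sigma=\min\{\rho,(m/C_1)^{1/k}\},\qquad
\nu=\lfloor m/(C_1\sigma^k)\rfloor\ge1 .
\]
Then $\M(Z)\le m$ and $\Fill(Z)\ge c\,m\sigma$. Letting $\rho\to\delta$
completes the proof of \eqref{profile}.

An open $r$-simplex has simplicial sections of every dimension between $1$
and $r$, obtained by replacing several vertices by their barycenter. So
Proposition \ref{rank} shows that $\delta_{k+1}=\infty$ exactly when $k<r$.
This holds both for $K=D$ and in the setting of Corollary \ref{groups}. Now
(i) follows from \eqref{profile}, and (ii) from \eqref{linear}.
\end{proof}

\section{Some spectral and asymptotic geometry}\label{sec-asympt}

In top degree fillings are unique, which leads to the spectral statement.

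\begin{proof}[Proof of Corollary \ref{spectrum}]
By the constancy theorem, a smooth domain $U\Subset D$ is the only chain
filling $\partial U$. Since $\delta\ge c$ by Lemma \ref{ball}, inequality
\eqref{linear} with $k=n-1$ gives $I(D)\ge c/\delta$.

John's theorem and a partition of unity provide a smooth Riemannian metric on
$D$ that is $C$-bi-Lipschitz to $h$. Cheeger's inequality for this metric
gives $\lambda_1(D)\ge c\,I(D)^2\ge c/\delta^2$.

For the upper bounds, let $\rho<\delta$ and let $\iota:B_\rho\to D$ be as in
Lemma \ref{ball}, with $j=n$. Take for $U$ the interior of
$\iota(B_{\rho/2})$, and take $\varphi=\rho/2-|\iota^{-1}|$ on $U$, extended
by zero. These give $I(D)\le C/\rho$ and $\lambda_1(D)\le C/\rho^2$. Now let
$\rho\to\delta$. The last assertion is Proposition \ref{rank} with $j=n$.
\end{proof}

It remains to treat normed spaces. The differentiation step below follows
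Kirchheim \cite{Ki}. The counting step is the familiar fact that a tropically
nonsingular matrix is nonsingular.

\begin{proof}[Proof of Theorem \ref{normed}]
By Theorem \ref{simplex}, (ii) implies (i). Assume (i), and fix a
nonprincipal ultrafilter $\omega$ on $\mathbb N$. Each sequence
$(\phi_R)_{R\in\mathbb N}$ in $\A$ defines a function on $E$ by
\[
\eta(x)=\lim_\omega\frac1R\log\frac{\phi_R(f(Rx))}{\phi_R(f(0))}.
\]
By \eqref{birkhoff} and \eqref{harnack}, these functions and their
differences are $L$-Lipschitz. Given $x,y\in E$, choose for each $R$ two
functions that come within $1$ of the supremum in \eqref{birkhoff} for the
points $f(Rx)$ and $f(Ry)$. Do this for all pairs in a countable dense subset
of $E$. We obtain functions $\eta_1,\eta_2,\dots$, coming from sequences
$(\phi_{a,R})_R$, such that
\begin{equation}\label{norming}
\|x-y\|\le\sup_{a,b}\bigl[(\eta_a-\eta_b)(x)-(\eta_a-\eta_b)(y)\bigr]
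\qquad\text{for all }x,y\in E.
\end{equation}

By Rademacher's theorem, all $\eta_a$ are differentiable at almost every $z$.
At such a point,
\[
G(z,v)=\sup_{a,b}\,d_z(\eta_a-\eta_b)(v)
\]
is a seminorm in $v$, bounded by $L\|v\|$. Fix $v$. On almost every line
parallel to $v$, \eqref{norming} gives
\[
t\|v\|\le\int_0^tG(z+\tau v,v)\,d\tau\qquad(t>0).
\]
By Lebesgue's differentiation theorem, $G(z,v)\ge\|v\|$ for almost every $z$.
Letting $v$ run through a countable dense set, we find one point $z$ with
\begin{equation}\label{tangent}
\|v\|\le G(z,v)\le L\|v\|\qquad\text{for all }v\in E.
\end{equation}

Put $\ell_a=d_z\eta_a$. We claim that the convex hull of finitely many
$\ell_a$ has at most $n+1$ vertices. If not, then after relabelling there are
$v_1,\dots,v_{n+2}\in E$ with $\ell_i(v_i)>\ell_a(v_i)$ for all distinct
$a,i\le n+2$. Let $z_i=z+\epsilon v_i$. For small $\epsilon>0$ and every
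permutation $\sigma\ne\mathrm{id}$ of $\{1,\dots,n+2\}$,
\[
\sum_i\eta_{\sigma(i)}(z_i)-\sum_i\eta_i(z_i)
=\epsilon\sum_i\bigl(\ell_{\sigma(i)}(v_i)-\ell_i(v_i)\bigr)+o(\epsilon)<0 .
\]
Fix such an $\epsilon$ and expand the determinant of the matrix
\[
\bigl(\phi_{a,R}(f(Rz_i))\bigr)_{a,i\le n+2}.
\]
The ratio of any other term to the diagonal term tends to $0$ along $\omega$.
So the determinant is nonzero for some $R$. This is impossible, because the
affine functions on $\R^n$ form a space of dimension $n+1$. The claim is
proved.

The $\ell_a$ form a bounded set. Their closed convex hull is therefore a
Hausdorff limit of polytopes with at most $n+1$ vertices, and so is the convex
hull of some $T_0,\dots,T_n$. Thus $G(z,v)=\max_iT_i(v)-\min_iT_i(v)$, and
\eqref{tangent} is (ii).

For $L=1$, the unit ball of $E$ is cut out by the $n(n+1)$ inequalities
$(T_a-T_b)(v)\le1$, $a\ne b$. Hence it is a polytope, and $E$ is not the
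Euclidean plane.
\end{proof}

The linear inequality also holds for fillings of prescribed topological type.
Suppose that $\delta_{k+1}(K)<\infty$, and let $\Sigma$ be a compact smooth
$(k+1)$-manifold with boundary. Then every Lipschitz map $z:\partial\Sigma\to
K$ has a Lipschitz extension to $\Sigma$, with values in $K$, whose
parametrized volume is at most $C(1+\delta_{k+1}(K))$ times that of $z$, up to
an arbitrarily small additive error. Indeed, some extension $F$ exists by
convexity. The estimate \eqref{jacobian} applies to $f\circ F$, and the
homotopy from Lemma \ref{homotopy} can be attached along a collar without
changing $\Sigma$. The argument leading to \eqref{linear} then goes through
unchanged. In particular, from the rank on, spheres in a Hilbert geometry
bound balls of linear volume.

\end{document}
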